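\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{construction}[equation]{Construction}
\newtheorem{notation}[equation]{Notation}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\fm}{\mathfrak{m}}
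\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PD}{PD}

\begin{document}
\title{Branched covers classify surfaces with finite cyclic knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally flat surface with knot group $\Z_d$, $d\geq1$, in a simply-connected $4$-manifold is determined by its genus, its Euler number and the pointed equivariant intersection form of its $d$-fold branched cover. The surface may be nonorientable and may bound any knot. This removes the relative $k$-invariant, the spin conditions and the hypothesis on the knot from a theorem of Conway and Kasprowski. We also classify these surfaces up to isotopy and determine which forms occur. It follows that homologous surfaces of the same nonminimal genus are isotopic, and that $\Z_2$-surfaces in $S^4$ correspond bijectively to odd unimodular lattices. In $\C P^2$, the degree and genus determine the surface, except precisely when the degree is even and at least six and the genus is minimal.
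\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is locally flat surfaces with finite cyclic knot group. Let $X$ be a simply-connected $4$-manifold that is closed or has boundary $S^3$. For $d\geq1$, a \emph{$\Z_d$-surface} is a connected surface $S\subset X$, closed or bounded by a knot $K$, with $\pi_1(X\setminus S)\cong\Z_d$. When $d=1$, homologous orientable surfaces of equal genus are isotopic, by Boyer \cite{Boy} and Pyronneau \cite{Pyr}. Lee and Wilczy\'nski \cite{LW90,LW93} classified $\Z_d$-spheres by the pointed equivariant intersection form of the branched cover. Conway and Kasprowski \cite[Theorems 1.6 and 1.17]{CK26} recently found a criterion for equivalence in every genus. It involves the form of the exterior, a compatible identification of normal bundles, a relative $k$-invariant and conditions on spin structures. For composite $d$ it assumes that the branched cover $\Sigma_d(K)$ is a rational homology sphere. They leave open whether this assumption is needed, and they identify the $k$-invariant as an obstacle to applications in positive genus.

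The main result here (Theorem \ref{thm:main}) is that the invariant of Lee and Wilczy\'nski is complete for all $\Z_d$-surfaces and all knots. We then identify the set of isotopy classes with an explicit set of lattices (Theorem \ref{thm:count}), and give conditions under which it has one element (Theorem \ref{thm:unique}).

\subsection{Sample applications}
We start with three consequences that need no notation.

\begin{theorem}\label{thm:nonmin}
Let $S_0,S_1\subset X$ be homologous and homeomorphic $\Z_d$-surfaces with the same boundary and Euler number. Suppose that some $\Z_d$-surface of smaller genus has the same boundary, homology class, orientability and Euler number. Then $S_0$ and $S_1$ are isotopic rel.\ boundary.
\end{theorem}

For orientable surfaces with $b_2(X)>|\sigma(X)|+2$, equivalence was proved by Sunukjian \cite[Theorem 7.4]{Sun} in the closed case and by Pencovitch \cite[Theorem 1.2]{Pen26} when $H_1(\Sigma_d(K))=0$. Theorem \ref{thm:nonmin} gives an isotopy and assumes nothing about $X$ or $K$.

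\begin{theorem}\label{thm:S4}
The intersection form of the double branched cover defines a bijection from isotopy classes of $\Z_2$-surfaces in $S^4$ to isometry classes of odd unimodular symmetric forms over $\Z$. In particular, a $\Z_2$-surface in $S^4$ is topologically unknotted if it is smooth, or if its nonorientable genus is at most $8$.
\end{theorem}

Unknotting was known when the form is indefinite \cite{COP} or the genus is at most $5$ \cite{Law,COP,Pen24}. Conway and Galvin \cite{CG} realised the forms $b\oplus(1)$ with $b$ even and definite. This gave knotted examples in every genus at least $9$ and left genera $6,7,8$ open.

\begin{theorem}\label{thm:CP2}
Let $d\geq1$ and $g\geq\max(0,\lfloor d^2/4\rfloor-1)$. Up to isotopy there is exactly one $\Z_d$-surface of genus $g$ representing $d[\C P^1]\in H_2(\C P^2)$, unless $d\geq6$ is even and $g=d^2/4-1$. In that case there are at least two inequivalent ones.
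\end{theorem}

These are all the genera that occur \cite{LW97}. The case $(d,g)=(2,0)$ is due to Conway and Orson \cite{CO}. The theorem implies that a $\Z_d$-surface with the degree and genus of a nonsingular plane curve is topologically isotopic to that curve.

\subsection{The classification}
Let $\pi=\Z_d$ and $\Lambda=\Z[\pi]$. Write $\Sigma_d(S)$ for the $d$-fold branched cover of a $\Z_d$-surface, and
\[L(S):=H_2(\Sigma_d(S))\]
for its second homology, equipped with the $\pi$-action and the intersection form. Set $\Bbbk=\Z$ if $S$ is orientable and $\Bbbk=\Z_2$ otherwise. Intersection with the branch set, projection to $X$, and restriction to the boundary define maps
\[z\colon L(S)\to\Bbbk,\qquad \pr\colon L(S)\to H_2(X),\qquad \partial\colon L(S)^*=H^2(\Sigma_d(S))\to H^2(\Sigma_d(K)).\]
An equivariant isometry $G\colon L(S_0)\to L(S_1)$ is \emph{pointed} if $z\circ G=z$ and $\partial\circ G^*=\partial$. The second condition is vacuous for closed surfaces. By Lemma \ref{lem:kappa}, $G$ induces an isometry $\ol G\colon H_1(S_0;\Z_d)\to H_1(S_1;\Z_d)$. The \emph{quadratic form} of a characteristic surface means its Freedman--Kirby or Guillou--Marin form.

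\begin{theorem}\label{thm:main}
Let $d\geq1$, and let $S_0,S_1\subset X$ be homeomorphic $\Z_d$-surfaces with the same Euler number that are closed or bound the same knot.
\begin{enumerate}
\item The surfaces are equivalent rel.\ boundary if and only if there is a pointed isometry $L(S_0)\to L(S_1)$.
\item They are isotopic rel.\ boundary if and only if there is a pointed isometry $G$ with $\pr\circ G=\pr$.
\item A rel.\ boundary homeomorphism $\theta\colon S_0\to S_1$ extends to a rel.\ boundary homeomorphism of $X$ if and only if $\theta_*=\ol G$ for some pointed isometry $G$ and, when $d$ is odd and the surfaces are characteristic, $\theta$ preserves the quadratic forms.
\end{enumerate}
\end{theorem}

By (3), every mapping class of $S$ that acts trivially on $H_1(S;\Z_{2d})$ extends over $X$. Compare \cite[Theorem 1.12]{CK26} and, for complex curves, \cite{LL}. In terms of the exteriors $X_{S_i}$, we obtain the following form of \cite[Theorems 1.6 and 1.17]{CK26}.

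\begin{corollary}\label{cor:CK}
Let $S_0,S_1$ be as in Theorem \ref{thm:main}, and either both characteristic or both ordinary. They are equivalent rel.\ boundary if and only if there exist
\begin{itemize}
\item an isometry $F$ of the equivariant intersection forms of the exteriors, and
\item an isomorphism $H$ of normal bundles, equal to the identity over $K$ and compatible with the maps to $\pi$,
\end{itemize}
such that $F$ and $\id\cup H|$ induce the same map $H_1(\partial X_{S_0};\Lambda)\to H_1(\partial X_{S_1};\Lambda)$.
\end{corollary}

Thus, for $d\geq1$, the conditions on the $k$-invariant, on spin structures, on quadratic forms and on $\Sigma_d(K)$ can all be deleted from those theorems.

\subsection{Counting surfaces with fixed invariants}
A \emph{marked form} is a $\Lambda$-lattice $L$ with a $\pi$-invariant symmetric form and $\Lambda$-linear maps $\pr\colon L\to H_2(X)$ and $\partial\colon L^*\to H^2(\Sigma_d(K))$. Let $\cH$ be the hyperbolic plane over $\Lambda$, marked by the augmentation $\cH\to H_2(S^2\times S^2)$. Then $L(S)\oplus\cH^k$ is the marked form of $S\subset X\#k(S^2\times S^2)$. We call $L$ and $L'$ \emph{stably isomorphic} if $L\oplus\cH^k\cong L'\oplus\cH^k$ as marked forms for some $k$.

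\begin{theorem}\label{thm:count}
Fix a $\Z_d$-surface $S$. Consider the rel.\ boundary isotopy classes of $\Z_d$-surfaces with the same boundary, homology class, homeomorphism type and Euler number as $S$. The assignment $S'\mapsto L(S')$ is a bijection from this set to the set of isomorphism classes of marked forms that are stably isomorphic to $L(S)$.
\end{theorem}

Set $n=b_2(X)+b_1(S)$, and let $e$ be the Euler number of $S$. For $0<j<d$ and $\omega=\exp(2\pi\mathrm{i}j/d)$, the $\omega$-eigenspace of $L(S)\otimes\C$ has dimension $n$. Its nullity is the Levine--Tristram nullity $\eta_K(\omega)$. With the sign conventions of \cite{CK26}, its signature is \cite{Gil,GL}
\[\sigma_\omega=\sigma(X)-\frac{2j(d-j)}{d^2}\,e+\sigma_K(\omega).\]

\begin{theorem}\label{thm:unique}
The set in Theorem \ref{thm:count} has one element if $d=1$, or if both of the following hold.
\begin{enumerate}
\item[(i)] For each divisor $m>1$ of $d$, some root of unity $\omega$ of order $m$ satisfies $|\sigma_\omega|+\eta_K(\omega)<n$.
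\item[(ii)] We have $n\geq3$, and the $\Lambda$-module $H_1(\Sigma_d(K))$ is generated by $n-2$ elements.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{thm:unique} is new even in genus zero. The results for spheres \cite{LW93} and discs \cite[Theorem 1.3]{CK26} require a strict inequality at \emph{every} $d$-th root of unity, including $1$, and so exclude definite $X$. They also assume $b_2(X)>6$ (or, for spheres, one of the substitutes in \cite[Addendum 1]{LW93}), and for discs $H_1(\Sigma_d(K))=0$. For $d=1$, the orientable case is \cite{Boy,Pyr}, and projective planes of odd Euler number are treated in \cite[Theorem 1.2]{CK26}. Proposition \ref{prop:nonunique} shows that (i) cannot be omitted.
\end{remark}

\subsection{Strategy and outlook}
A homeomorphism between the boundaries of two exteriors extends once the second homotopy group of their union contains a suitable Lagrangian. This criterion is a reworking of the obstruction theory of \cite{HK88a,CK25}. The main new step is to build the Lagrangian from a pointed isometry. The identification of normal bundles is chosen during the construction, and this freedom absorbs the $k$-invariant. Theorems \ref{thm:count} and \ref{thm:unique} follow the scheme of stabilising and cancelling from \cite{LW90,HK93}, with the cancellation carried out by the strong approximation method of Eichler and Kneser.

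We say nothing new about knot group $\Z$, for which see \cite{CP}. When (i) or (ii) fails, Theorem \ref{thm:count} reduces the count to a class number, which we do not evaluate in general.

\subsection*{Organisation}
Section \ref{sec:covers} computes the homology of branched covers. Section \ref{sec:lagr} proves the Lagrangian criterion, and Section \ref{sec:spin} discusses gluing maps and spin structures. Section \ref{sec:main} proves Theorem \ref{thm:main} and Section \ref{sec:pairs} deduces Corollary \ref{cor:CK}. Section \ref{sec:stable} proves Theorem \ref{thm:count}. Section \ref{sec:cancel} proves Theorems \ref{thm:unique} and \ref{thm:nonmin}, and Section \ref{sec:appl} treats $S^4$ and $\C P^2$.

\subsection*{Conventions}
All manifolds are topological and compact. Four-manifolds and orientable surfaces are oriented, and homeomorphisms preserve these orientations. The class $x=[S]$ has coefficients in $\Bbbk$. If $S$ is orientable then $x$ has divisibility $d$; otherwise $d\leq2$, with $d=2$ exactly when $x=0$ \cite[Section 2]{CK26}. Euler numbers are relative to the Seifert framing. Removing a standard ball pair turns a closed surface into one bounded by the unknot, without changing $X_S$ or $L(S)$. So in the general arguments we assume $\partial X=S^3$, and we identify $H_2(X)$ with $H_2(X,\partial X)$.

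The meridian $t$ generates $\pi$. We write $I$ for the augmentation ideal, $\cN$ for the norm element, $\Tr(a)=a+\ol a$ and $s=(1-t)(1-t^{-1})=\Tr(1-t)$. A \emph{lattice} is a finitely generated $\Lambda$-module that is free over $\Z$, and $L^*=\Hom_\Z(L,\Z)$. An invariant form $y\cdot y'$ determines the hermitian form $\lambda(y,y')=\sum_{g\in\pi}(y\cdot gy')g$. The $p$-adic integers are denoted $\wh\Z_p$.

\section{Branched covers of surfaces}\label{sec:covers}

This section relates $L(S)$ to the exterior and to $H_1(S)$, and records some parity formulas.

\begin{notation}\label{not:cover}
Fix a $\Z_d$-surface $S$ with boundary $K$, and set $L=L(S)$ and $M=H_2(\wt X_S)=\pi_2(X_S)$. The simply-connected manifold $\Sigma=\Sigma_d(S)$ is the union of $\wt X_S$ and a disc bundle $\wt\nu$ over the branch set, which we identify with $S$. Let $\wt T$ be the circle bundle and $\wt\mu$ its fibre. Then $\partial\wt X_S=\wt E_K\cup\wt T$, where $\wt E_K$ is the $d$-fold cover of the knot exterior.

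The adjoint $\ell\colon L\to L^*$ has cokernel $B:=H^2(\Sigma_d(K))\cong H_1(\Sigma_d(K))$ and kernel $\rad\cong B^*$. Moreover $H_1(\wt E_K)\cong\Z\wt\mu\oplus B$. As $B$ is a quotient of the Alexander module, both $B$ and $\rad$ are killed by the symmetrised Alexander polynomial $\Delta$. Since $\Delta(1)=1$, the element $1-t$ acts invertibly on $B$ and on $\rad$, and $1-\Delta=\Tr(a)$ for some $a\in\Lambda$.
\end{notation}

\begin{lemma}\label{lem:seq}
There are exact sequences of $\Lambda$-modules
\[0\to R\to M\to L\xrightarrow{z}\Bbbk\to0,\qquad 0\to L\to P\to H_1(S)\to0.\]
Here $R$ is the image of $H_2(\wt T)$ and is free abelian with trivial action, and $P=H_2(\Sigma,S)\cong\Lambda^n$. The map $\pr$ is onto with kernel $\ker\cN$, and $\lambda(y,y')$ has augmentation $\pr y\cdot\pr y'$.
\end{lemma}
\begin{proof}
These are the sequences of the pairs $(\Sigma,\wt X_S)$ and $(\Sigma,S)$. We use $H_3(\Sigma)=0$ and the Thom isomorphism $H_{k+2}(\Sigma,\wt X_S)\cong H_k(S;\Z^w)$, where $w=w_1(S)$. The finite free $\Lambda$-complex of $(\wt X_S,\wt T)$ has homology $P$, concentrated in degree $2$ and free over $\Z$. Hence $P$ is stably free with $P\otimes_\Lambda\Z=H_2(X,S)\cong\Z^n$. It is free because $\Lambda$ is commutative of dimension one. The surjection $P\to H_2(X,S)$ commutes with the maps to $H_1(S)$, so $\pr$ is onto. The remaining statements follow from the transfer.
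\end{proof}

For a loop $\gamma\subset S$, choose a $2$-chain $D$ in $\Sigma$ with boundary $\gamma$, and set $\kappa(\gamma)=[(1-t)D]\in\ker\cN\subset L$. For prime $d$, the first assertion below goes back to Edmonds \cite{Edm}.

\begin{lemma}\label{lem:kappa}
The map $\kappa$ induces an isomorphism $H_1(S;\Z_d)\to\ker\cN/(1-t)L$. With a sign independent of $S$, we have
\[\lambda(\kappa\gamma,\kappa\gamma')\equiv\pm(\gamma\cdot\gamma')(1-t)\pmod{I^2}.\]
Since $I/I^2\cong\Z_d$, an equivariant isometry $G\colon L(S_0)\to L(S_1)$ induces an isometry $\ol G$ of the $\Z_d$-intersection forms of the surfaces.
\end{lemma}
\begin{proof}
Up to sign, $\kappa$ is the connecting map $\wh H^0(\pi;H_1(S))\to\wh H^1(\pi;L)$ in Tate cohomology. It is an isomorphism because $P$ is free.

For the formula we may assume $d\geq2$. Take $\gamma$ and $\gamma'$ transverse. Let $D$ consist of a radial annulus in $\wt\nu$ and a surface in $\wt X_S$, and choose $D'$ likewise, in general position. The intersections in $\wt X_S$ contribute a multiple of $s\in I^2$. All others lie in the fibres over $\gamma\cap\gamma'$. In such a fibre, $(1-t)D$ is an arc whose endpoints are $2\pi/d$ apart, and so is $t^k(1-t)D'$. The two pairs of endpoints are linked for exactly two consecutive values of $k$, with opposite signs. The fibre therefore contributes $\pm t^k(1-t)$, with sign determined by that of the crossing.
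\end{proof}

Let $g$ be an involution of a $4$-manifold whose fixed set $\Phi$ is a possibly empty surface. Then
\begin{equation}\label{eq:arnold}
y\cdot gy\equiv y\cdot\Phi\pmod2,
\end{equation}
because $g$ pairs up the intersection points away from $\Phi$.

\begin{lemma}\label{lem:parity}
Let $y\in L$.
\begin{enumerate}
\item We have $y\cdot y+z(y)\equiv\pr y\cdot\pr y+\pr y\cdot x\pmod2$. So $S$ is characteristic if and only if $y\cdot y\equiv z(y)$ for all $y$.
\item If $z(y)=0$, then $\lambda(y,y)=\pr y\cdot\pr y+sc$ for some $c=\ol c\in\Lambda$.
\item If $S$ is nonorientable and $d=2$, then $z(y)\equiv y\cdot ty$, and $z$ is nonzero on $\ker\cN$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\pr y\cdot x=dz(y)$ and $\pr y\cdot\pr y=\sum_ky\cdot t^ky$. The terms $k$ and $-k$ are equal, so (1) follows from \eqref{eq:arnold}. For (2), the element $\lambda(y,y)-\pr y\cdot\pr y$ is self-conjugate and lies in $I$. If $d$ is even, its coefficient at $t^{d/2}$ is even. It is thus an integral combination of the elements $2-t^k-t^{-k}$, each of which is $s$ times a self-conjugate element. For (3), combine \eqref{eq:arnold} with Lemma \ref{lem:kappa} applied to a one-sided curve.
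\end{proof}

In particular $z$ is determined by $x$ and the marked form. Hence an isomorphism between the marked forms of homologous surfaces is automatically pointed.

\section{Lagrangians and $4$-manifolds with boundary}\label{sec:lagr}

This section gives a criterion for extending a boundary homeomorphism, with no hypothesis on the homology of the boundary.

Let $V_0,V_1$ be $4$-manifolds with connected boundary and fundamental group $\pi$, such that each map $\pi_1(\partial V_i)\to\pi$ is onto. Let $h\colon\partial V_0\to\partial V_1$ be a homeomorphism compatible with these maps. The input from surgery theory is the following.

\begin{proposition}[{\cite[Proposition 4.6]{LW93}, in the form \cite[Proposition 1.5]{CK25}}]\label{prop:surgery}
If $\ks(V_0)=\ks(V_1)$ and $h$ extends to a homotopy equivalence $V_0\to V_1$, then $h$ extends to a homeomorphism that induces the same map $H_2(\wt V_0)\to H_2(\wt V_1)$.
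\end{proposition}

Set $U=-V_0\cup_hV_1$, so that $\pi_1(U)=\pi$, and write $\Pi=H_2(\wt U)$ and $M_i=H_2(\wt V_i)$. By Poincar\'e duality, $\Pi$ is unimodular, and $M_0,M_1\subset\Pi$ are primitive sublattices, each the orthogonal complement of the other.

\begin{theorem}\label{thm:lagr}
Suppose that $\ks(V_0)=\ks(V_1)$ and that $\Pi=\cL\oplus M_1$ for a submodule $\cL$ with $\cL=\cL^\perp$. Let $r\colon\Pi\to M_1$ be the projection. Then $h$ extends to a homeomorphism $V_0\to V_1$ that induces $r|_{M_0}$.
\end{theorem}
\begin{proof}
We first show that the coinvariants $\Gamma(M_1)_\pi$ are torsion-free, as in \cite{HK88a}. Here $\Gamma(M_1)\subset M_1\otimes M_1$ is Whitehead's group of symmetric tensors. By duality, $H^k(V_1;A)=H_{4-k}(V_1,\partial V_1;A)=0$ for $k\geq3$ and every $\Lambda$-module $A$. So $M_1$ is a third syzygy of $\Z$, and by Schanuel's lemma it is a summand of $I\oplus\Lambda^k$ for some $k$. Now
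\[\Gamma(I\oplus\Lambda^k)=\Gamma(I)\oplus(I\otimes\Lambda^k)\oplus\Gamma(\Lambda^k).\]
The middle term is free and the last is a permutation module. Augmenting one tensor factor gives a split exact sequence $0\to\Gamma(I)\to\Gamma(\Lambda)\to\Lambda\to0$. Thus $\Gamma(M_1)$ is a summand of a permutation module, and its coinvariants are torsion-free.

Let $W\supset V_1$ be the Postnikov $2$-type of $V_1$. Up to homotopy, $U$ is obtained from $V_1$ by wedging on $2$-spheres and attaching cells of dimension at least $3$. Map the $2$-spheres to $W$ according to $r$. The attaching maps of the $3$-cells become null-homotopic, so we obtain $c\colon U\to W$ that extends the inclusion of $V_1$ and induces $r$.

The pair $(W,V_1)$ is $3$-connected, and $\pi_4(W,V_1)=H_4(\wt W)=\Gamma(M_1)$. So the only obstruction to deforming $c$ into $V_1$ rel.\ $V_1$ lies in
\[H^4(V_0,\partial V_0;\Gamma(M_1))\cong\Gamma(M_1)_\pi.\]
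Passing to universal covers applies the norm map $\Gamma(M_1)_\pi\to\Gamma(M_1)$, which is injective because its kernel is torsion. The image of the obstruction is $\wt c_*[\wt U]$. Viewed as a symmetric form on $M_1^*$, this is $(u,v)\mapsto r^*u\cdot r^*v$, where we identify $\Pi^*$ with $\Pi$. It vanishes, since $r^*$ has image $\cL^\perp=\cL$.

We obtain a retraction $U\to V_1$, whose restriction to $V_0$ extends $h$ and induces $r|_{M_0}$. Taking orthogonal complements in $\Pi=\cL\oplus M_1$ gives $\Pi=\cL\oplus M_0$, so $r|_{M_0}$ is an isomorphism. The $\wt V_i$ have reduced homology only in degree $2$, so our map is a homotopy equivalence. Now apply Proposition \ref{prop:surgery}.
\end{proof}

\section{Gluing maps and spin unions}\label{sec:spin}

We describe the boundary homeomorphisms to which Theorem \ref{thm:lagr} will be applied, and when the resulting union is spin. Let $S_0,S_1$ be as in Theorem \ref{thm:main}. Objects associated with $S_i$ carry a subscript $i$.

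\begin{construction}\label{cons:glue}
Let $\theta\colon S_0\to S_1$ be a rel.\ boundary homeomorphism, and use it to write $S$ for either surface. Both bundles $\wt\nu_i$ have relative Euler number $e/d$. So $\theta$ is covered by an isomorphism $H\colon\wt\nu_0\to\wt\nu_1$ that is the identity over $\partial S$. It commutes with $\pi$, which rotates the fibres. Thus $H$ descends to the normal bundles in $X$ and gives a homeomorphism $h\colon\partial X_{S_0}\to\partial X_{S_1}$.

We use the notation $U$ and $\Pi$ of Section \ref{sec:lagr} with $V_i=X_{S_i}$. By additivity, the two exteriors have the same signature and Kirby--Siebenmann invariant. The exact sequence for the gluing along $\wt T$ reads
\[H_2(\wt X_{S_0}\cup_{\wt E_K}\wt X_{S_1})\to\Pi\xrightarrow{\ \partial_S\ }H_1(\wt T,\partial\wt T)=H_1(S,\partial S)\to0.\]

Given an oriented curve $c\subset S$, we can \emph{twist} $H$ along $c$, by composing it with a full rotation of the fibres as one crosses $c$. This changes the image under $H$ of a push-off of a loop $\gamma$ by $\pm(c\cdot\gamma)\wt\mu$. Every class in $H^1(S,\partial S;\Bbbk)$ is of the form $\PD(c)$ for a union $c$ of such curves.
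\end{construction}

The next lemma adapts arguments from \cite{Boy}, \cite[Section 6]{COP} and \cite[Section 5]{CK26}.

\begin{lemma}\label{lem:spin}\leavevmode
\begin{enumerate}
\item If the $S_i$ are characteristic, then their quadratic forms are isometric. If $\theta$ preserves these forms, then $U$ is spin for every $H$.
\item If the $S_i$ are ordinary and the $\wt X_{S_i}$ are spin, then there is $\beta\in H^1(S,\partial S;\Z_2)$ with $y\cdot y\equiv\beta(\partial_Sy)$ for all $y\in\Pi$. Twisting $H$ along $c$ adds $\PD(c)$ to $\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The characteristic surface $-S_0\cup S_1\subset-X\cup X$ has Euler number zero, and the ambient manifold has $\sigma=0$ and $\ks=0$. By the topological Freedman--Kirby and Guillou--Marin congruences \cite[Section 9]{KT}, its Arf or Brown invariant vanishes. So the two quadratic forms have the same invariant and are isometric.

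Each $X_{S_i}$ has a unique spin structure that is nonbounding on the meridian. Its restriction to the circle bundle determines, and is determined by, the quadratic form \cite[Section 6]{KT}. Its restriction to the knot exterior is determined by the meridian. Hence $h$ matches the two spin structures.

(2) The function $y\mapsto y\cdot y\bmod2$ on $L_i$ vanishes on $\ker z_i$, and differs from $z_i$ by Lemma \ref{lem:parity}. So $\Sigma_i$ is spin. The two induced spin structures on $\partial\wt X_{S_1}$ are $\pi$-invariant and bounding on $\wt\mu$. Their difference $\beta$ is therefore invariant and vanishes on $\wt\mu$. It also vanishes on $B=(1-t)B$, so it lies in $H^1(S,\partial S;\Z_2)$. Its coboundary is $w_2(\wt U)$, which gives the formula. Finally, a full twist of a solid torus changes the spin structure along its core.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

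Theorem \ref{thm:main} will follow quickly from a realisation statement for pointed isometries.

\begin{proposition}\label{prop:realise}
Let $G\colon L_0\to L_1$ be a pointed isometry, and let $\theta\colon S_0\to S_1$ be a rel.\ boundary homeomorphism with $\theta_*=\ol G$. If $d$ is odd and the surfaces are characteristic, assume that $\theta$ preserves the quadratic forms. Then $\theta$ extends to a rel.\ boundary homeomorphism of $X$ whose lift to the branched covers induces $G$ modulo $\rad$.
\end{proposition}
\begin{proof}
We start with a retraction on the homology of $Z=-\Sigma_0\cup_\partial\Sigma_1$ and transport it to $\Pi$. As in Section \ref{sec:lagr}, $L_0$ and $L_1$ are mutual orthogonal complements in $H_2(Z)$. For an equivariant retraction $r\colon H_2(Z)\to L_1$, let $r^*\colon L_1^*\to H_2(Z)$ be its dual. Set $b=rr^*$, so that $r^*u\cdot r^*v=u(bv)$. This plays the role of the secondary obstruction of \cite{CK25}.

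\begin{claim}\label{cl:1}
After changing $G$ by a map with values in $\rad$, there is an equivariant retraction $r$ with $r|_{L_0}=G$ and $b=0$.
\end{claim}
\begin{proof}
Consider the Mayer--Vietoris sequence $0\to\rad\to H^2(Z)\to L_0^*\oplus L_1^*\to B$. Since $G$ is pointed, $(G^*,\id)\colon L_1^*\to L_0^*\oplus L_1^*$ takes values in the image of $H^2(Z)$. The obstruction to lifting it lies in $\Ext^1_\Lambda(L_1^*,\rad)$. Multiplication by $1-t$ on $L_1$ factors through the free module $P_1$. So $1-t$ kills this Ext group, while acting invertibly on $\rad$. The group therefore vanishes, and the dual of a lift is a retraction $r$ with $r|_{L_0}=G$.

For $y\in L_1$, the classes $r^*\ell y$ and $y-G^{-1}y$ pair identically with $L_0+L_1$. They thus differ by an element of $\rad$. Applying $r$ shows that $b\ell(L_1)\subset\rad$, and so $\ell b\ell=0$. Since $\Delta L_1^*\subset\ell(L_1)$, we get $\Delta^2b=0$. As $\Q[\pi]$ is a product of fields, $\Delta b=0$. Hence $b=\Tr(a)b$, with $a$ as in Notation \ref{not:cover}.

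Replace $r^*$ by $r^*-aG^{-1}b$. This is again dual to a retraction, because $L_0\perp L_1$. Recalling that $Z$ induces the negative of the form on $L_0$, we compute the new $b$ and $G$ to be
\[b'=b-\Tr(a)b-a\ol a\,b\ell b=-a\ol a\,b\ell b,\qquad G'=(1+\ol a\,b\ell)G.\]
Since $b\ell$ has image in $\rad$ and square zero, $G'$ is an isometry congruent to $G$ modulo $\rad$. Also $b'\ell=0$. Repeating the step therefore gives $b''=-a\ol a\,b'\ell b'=0$.
\end{proof}

As $\rad=(1-t)\rad$, this change affects none of $z_1G$, $\pr G$ and $\ol G$. Let $\wh S=-S_0\cup S_1\subset Z$. The invariant functionals $z_1r$ and $y\mapsto y\cdot\wh S$ agree on $L_0+L_1$. They agree everywhere, because $H_2(Z)/(L_0+L_1)\cong B=(1-t)B$. In other words $[\wh S]=r^*z_1$ over $\Bbbk$, and since $b=0$ we obtain
\begin{equation}\label{eq:Shat}
z_1r(y)=y\cdot\wh S,\qquad r[\wh S]=0\in L_1\otimes\Bbbk.
\end{equation}

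Let $Z_\theta$ be obtained from $Z$ by collapsing each fibre of $\wt\nu_0$ and $\wt\nu_1$ to a point and identifying $S_0$ with $S_1$ by $\theta$. Up to homotopy, this attaches $S\times[0,1]$ to $Z$ along $\wh S$. Hence $H_1(Z_\theta)=0$, and there is an exact sequence
\begin{equation}\label{eq:Ztheta}
H_2(S,\partial S)\to H_2(Z)\to H_2(Z_\theta)\xrightarrow{\partial_S}H_1(S,\partial S)\to0.
\end{equation}
With coefficients in $\Bbbk$, the first map has image generated by $[\wh S]$.

\begin{claim}\label{cl:2}
The retraction $r$ extends to an equivariant map $r'\colon H_2(Z_\theta)\to L_1$.
\end{claim}
\begin{proof}
Let $A\subset H_2(Z_\theta)$ be the preimage of the torsion subgroup of $H_1(S,\partial S)$. If $S$ is orientable, then $A=H_2(Z)/[\wh S]$, and $r$ descends to $A$ by \eqref{eq:Shat}. Otherwise $H_2(Z)$ has index two in $A$. For $y\in A$, the class $2y\in H_2(Z)$ dies in $H_2(Z_\theta;\Z_2)$, so it is a multiple of $[\wh S]$ modulo $2$. By \eqref{eq:Shat}, we may define $r'(y)=r(2y)/2$.

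Choose loops $\gamma_j\subset S_0$ that form a basis of $H_1(S,\partial S)$ modulo torsion. Capping off $\gamma_j$ in $\Sigma_0$ and $\theta\gamma_j$ in $\Sigma_1$ gives classes $y_j$ with $H_2(Z_\theta)=A\oplus\bigoplus_j\Z y_j$. We have $(1-t)y_j=\kappa_0(\gamma_j)-\kappa_1(\theta\gamma_j)$. Because $\theta_*=\ol G$, the image of this class under $r$ equals $(1-t)w_j$ for some $w_j\in L_1$. Setting $r'(y_j)=w_j$ gives an equivariant extension.
\end{proof}

For every $H$ covering $\theta$, collapsing the fibres of $\wt T$ gives a map $\wt U\to Z_\theta$ compatible with $\partial_S$. Let $\ol r\colon\Pi\to L_1$ be the composite of the induced map with $r'$. It restricts to the natural map on $M_1$, and to the natural map followed by $G$ on $M_0$.

\begin{claim}\label{cl:3}
We can choose $H$ so that $\ol r$ has image $\ker z_1=M_1/R$.
\end{claim}
\begin{proof}
Classes from $\wt X_{S_0}\cup_{\wt E_K}\wt X_{S_1}$ are disjoint from $\wh S$, so $z_1\ol r$ kills them by \eqref{eq:Shat}. Hence $z_1\ol r=\zeta\circ\partial_S$ for some $\zeta\in H^1(S,\partial S;\Bbbk)$. To compute $\zeta(\gamma)$, push $\gamma$ into $\wt T_0$, cap off this push-off in $\wt X_{S_0}$, and cap off its image under $H$ in $\wt X_{S_1}$. Twisting $H$ along $c$ changes the second cap by a chain bounded by $\pm(c\cdot\gamma)\wt\mu$. In $Z_\theta$ this chain becomes an element of $L_1$ on which $z_1$ has value $\pm c\cdot\gamma$. So twisting changes $\zeta$ by $\pm\PD(c)$, and we can arrange $\zeta=0$.
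\end{proof}

Let $J\subset\Pi$ be the image of the dual map $\ol r^*\colon(M_1/R)^*\to\Pi$. It is a primitive submodule, with
\[J^\perp=\ker\ol r,\qquad J^\perp\cap M_1=R,\qquad J^\perp+M_1=\Pi.\]
We check that $J$ is isotropic. The fundamental classes of $Z$ and $\wt U$ have the same image in $H_4(Z_\theta)$, as this group is detected by the local degrees on $\Sigma_0$ and $\Sigma_1$. For $u,v\in L_1^*$, the product $r'^*u\cup r'^*v$ therefore takes the same value on both. Its value on $Z$ is $u(bv)=0$. Since $L_1^*\to(M_1/R)^*$ has finite cokernel, $J$ is isotropic.

The lattices $M_0$ and $M_1$ have equal rank, so the unimodular lattice $E=J^\perp/J$ has twice the rank of $R$. The pairing $\Pi\to R^*$ is onto and kills $M_1$ and $J$. It therefore induces a surjection $E\to R^*$. We obtain an exact sequence
\begin{equation}\label{eq:E}
0\to R\to E\to R^*\to0
\end{equation}
in which $R$ is a Lagrangian, and we also see that $R^\perp=J+M_1$. The finite group $\pi$ acts trivially on both ends of \eqref{eq:E}, hence on the torsion-free group $E$.

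\begin{claim}\label{cl:4}
We can modify $H$ and $\ol r$, keeping the properties above, so that $E$ is even.
\end{claim}
\begin{proof}
If $d$ is even and $y\in J^\perp$, then $y\cdot y=y\cdot t^{d/2}y$. This is even by \eqref{eq:arnold}, since $\pi$ acts freely on $\wt U$. So assume that $d$ is odd. By Lemma \ref{lem:parity}, $G$ preserves the property of being characteristic. It also preserves the parity of $\ker z_i$. If the surfaces are characteristic, then $\Pi$ is even by Lemma \ref{lem:spin}(1). Two cases remain.

Suppose that $M_1$ is odd. Applying $\cN$ to a vector of odd square gives an invariant $v\in M_1$ of odd square. By \eqref{eq:E} there is $c\in R$ with $y\cdot y\equiv y\cdot c$ on $J^\perp$. Replace $\ol r$ by $y\mapsto\ol r(y)+(y\cdot c)\ol r(v)$. This does not change $\ol r$ on $M_0+M_1$. It changes $\ol r^*$ by a map into $R$, so $J$ stays isotropic. The new kernel consists of the vectors $y-(y\cdot c)v$ with $y$ in the old kernel, and these have even square.

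Suppose that $M_1$ is even and the surfaces are ordinary, and let $\beta$ be as in Lemma \ref{lem:spin}(2). If $\partial_Sy$ is torsion, then $y$ is orthogonal to the image $R$ of $H_2(\wt T)$. So $y\in J+M_1$, and $y\cdot y$ is even. Thus $\beta$ vanishes on torsion and lifts to $\wh\beta\colon H_1(S,\partial S)\to\Z$. Choose $v\in L_1$ with $z_1(v)=1$, and replace $r'$ by $y\mapsto r'(y)+\wh\beta(\partial_Sy)\cN v$. This is another extension of $r$, and it changes $\zeta$ by $d\wh\beta$. Twist $H$ so as to restore $\zeta=0$. The twist changes $\beta$ by $d\beta=\beta$, so $\Pi$ is now even.
\end{proof}

A Lagrangian of an even unimodular lattice has a Lagrangian complement. Choose one for $R\subset E$, and let $\cL\subset J^\perp$ be its preimage. It is a submodule because $\pi$ acts trivially on $E$. We have $\cL=\cL^\perp$ and $J^\perp=\cL\oplus R$. So $\Pi=\cL\oplus M_1$, and the projection to $M_1$ lifts $\ol r$. By Theorem \ref{thm:lagr}, $h$ extends over the exteriors. Together with $H$, this gives a rel.\ boundary homeomorphism $\Theta$ of $X$ that extends $\theta$. The pointed isometry $\Theta_*\colon L_0\to L_1$ agrees with $G$ on $\ker z_0$.

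If $S$ is nonorientable, then $\ker z_0$ has finite index, so $\Theta_*=G$. Otherwise $\Theta_*^{-1}G(y)=y+z_0(y)v$ for an invariant $v\in\ker z_0$. Since this map is an isometry, $v$ is orthogonal to $\ker z_0$. Hence $v\cdot v=0$, and then $2v\cdot y=0$ for all $y$. Thus $v$ is an invariant element of $\rad$, so $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In each item, necessity follows by lifting a homeomorphism to the branched covers. Sufficiency in (3) is Proposition \ref{prop:realise}.

For (1) we must find a suitable $\theta$. By Lemma \ref{lem:kappa}, $\ol G$ is an isometry. If $d$ is odd and the surfaces are characteristic, choose in addition an isometry of their quadratic forms, using Lemma \ref{lem:spin}(1). In the orientable case these data are realised by a homeomorphism, because the mapping class group surjects onto $\mathrm{Sp}_{2g}(\Z_k)$ for all $k$, including $k=2d$. In the nonorientable case $d\leq2$, and every isometry of the mod $2$ intersection form is realised \cite{GP}.

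For (2), if $\pr\circ G=\pr$ then the resulting homeomorphism is the identity on $H_2(X)$. Such a homeomorphism is isotopic to the identity rel.\ boundary, by \cite{Qui,GGHKP} and \cite{OP}.
\end{proof}

\section{Compatible pairs and pointed isometries}\label{sec:pairs}

We now pass from the data used in \cite{CK26} to a pointed isometry.

\begin{proof}[Proof of Corollary \ref{cor:CK}]
Necessity is clear. Given $F$ and $H$, write $h=\id\cup H|$. The hypothesis says that $(F^*)^{-1}$ induces $h_*$ on $H_1(\partial\wt X_{S_0})$. Dually, $F$ agrees with $h_*$ on the radical $H_2(\partial\wt X_{S_0})$. So $F(R_0)=R_1$, and $F$ descends to an isometry $F'\colon\ker z_0\to\ker z_1$.

The composite $L_i\to M_i^*\to H_1(\partial\wt X_{S_i})$ is $y\mapsto\pm z_i(y)\wt\mu$, and $h_*$ preserves $\wt\mu$. Hence, given $y_0\in L_0$ with $z_0(y_0)=1$, there is $y_1\in L_1$ with $z_1(y_1)=1$ and
\[y_1\cdot F'w=y_0\cdot w\qquad\text{for all }w\in\ker z_0.\]
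In the nonorientable case the forms are nondegenerate. Then $F'\otimes\Q$ sends $y_0$ to $y_1$ and restricts to an isometry $G\colon L_0\to L_1$.

In the orientable case, $(1-t)y_1-F'((1-t)y_0)$ is killed by $\cN$ and is orthogonal to $(1-t)L_1$. It therefore lies in $\rad$, and we make it zero by changing $y_1$ by an element of $\rad$. Extending $F'$ by $y_0\mapsto y_1$ now gives an equivariant isomorphism $G$ with
\[Gy\cdot Gy'-y\cdot y'=\nu\,z_0(y)z_0(y'),\qquad \nu:=y_1\cdot y_1-y_0\cdot y_0.\]
Let $\wh z_i\in L_i$ be the transfer of $[S_i]/d$. It is invariant, represents $z_i$, and has square $e/d$. If $e\neq0$, then $G\wh z_0-\wh z_1$ is an invariant element of $\rad$, hence zero, and so $\nu=0$.

If $e=0$, adding $\wh z_1$ to $y_1$ changes $\nu$ by $2$, so it suffices to make $\nu$ even. For even $d$, take $y=y_0$ and $y'=t^{d/2}y_0$ and apply \eqref{eq:arnold}. If $\ker z_1$ is even, then by Lemma \ref{lem:parity} the parity of $y_i\cdot y_i$ records whether $S_i$ is characteristic, so again $\nu$ is even. Otherwise $d$ is odd and $\ker z_1$ contains an invariant $v$ of odd square. Replacing $F'$ by $w\mapsto F'w+(F'w\cdot v)\wh z_1$ and $y_1$ by $y_1-v$ changes the parity of $\nu$.

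In all cases we have an isometry $G$ with $z_1G=z_0$. After inverting $1-t$, the maps $M_i\to L_i$ become isomorphisms, $G$ becomes $F$, and $h_*$ becomes the identity of $B$. So $G$ is pointed, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Stable isomorphism and realisation}\label{sec:stable}

This section proves Theorem \ref{thm:count}. Write $X_k=X\#k(S^2\times S^2)$.

\begin{notation}
Let $\be,\bff$ be the standard basis of $\cH$. Call $(u,a)\in L\times\Lambda$ \emph{admissible} if $\Tr(a)+\lambda(u,u)=0$. The associated Eichler transformation $E_{u,a}$ of $L\oplus\cH$ is the isometry
\[\be\mapsto\be+u+a\bff,\qquad\bff\mapsto\bff,\qquad y\mapsto y-\lambda(y,u)\bff\quad(y\in L).\]
Exchanging $\be$ and $\bff$ defines $E'_{u,a}$. These isometries preserve $\partial$, as does every isometry of the form $y\mapsto y+\sum_j\lambda(y,v_j)w_j$.
\end{notation}

Stable equivalence of surfaces is a standard application of modified surgery; see \cite{LW90,Pen26,CK26}. We also need control on $H_2(X)$.

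\begin{proposition}\label{prop:stable}
Homologous and homeomorphic $\Z_d$-surfaces with the same boundary and Euler number have stably isomorphic marked forms.
\end{proposition}
\begin{proof}
For $d=1$ both forms are $H_2(X)$, so let $d\geq2$. Set $C=\pr(\ker z_i)$. This is $x^\perp$ in the orientable case, and $H_2(X)$ otherwise by Lemma \ref{lem:parity}(3). By Lemma \ref{lem:parity}(1), $\wt X_{S_i}$ is spin if and only if $C$ is even. If so, Lemma \ref{lem:spin} provides $\theta$ and $H$ for which $\wt U$ is spin. In either case we can thus arrange that a normal $1$-smoothing of $U$ restricts to normal $1$-smoothings of both exteriors.

For finite cyclic groups, bordism over the normal $1$-type is detected by $\sigma$ and $\ks$ \cite[Proposition 1.1]{HK88b}, and these vanish for $U$. By \cite[Corollary 3]{Kre}, $h$ extends to a stable homeomorphism of the exteriors. We obtain a rel.\ boundary homeomorphism $(X_k,S_0)\to(X_k,S_1)$. Rename $X_k$ as $X$, and let $\phi$ be the induced isometry of $H_2(X)$. It suffices to lift $\phi\oplus\id$ to a $\partial$-preserving isometry of $L_1\oplus\cH^m$ for some $m$.

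The map $\phi-\id$ takes values in $C$ and kills $C^\perp$. So, for a basis $u_1,\dots,u_m$ of $C$, we can write
\[\phi(y)=y+\sum_{i,j}a_{ij}(y\cdot u_i)u_j.\]
As $\phi$ is an isometry, the integer matrices $A=(a_{ij})$ and $Q=(u_i\cdot u_j)$ satisfy $A+A^T+AQA^T=0$. Lift $u_i$ to $u_i'\in\ker z_1$. By Lemma \ref{lem:parity}(2), $\lambda(u_i',u_j')=u_i\cdot u_j+b_{ij}+\ol{b_{ji}}$ for some $b_{ij}\in I$. The vectors
\[\wt u_i=u_i'+\be_i-\sum_j\ol{b_{ji}}\,\bff_j\in L_1\oplus\cH^m\]
then satisfy $\lambda(\wt u_i,\wt u_j)=u_i\cdot u_j$. Hence $y\mapsto y+\sum a_{ij}\lambda(y,\wt u_i)\wt u_j$ is a $\partial$-preserving isometry.

Let $\phi'$ be the isometry of $H_2(X_m)$ that it covers, and let $N$ be the span of the classes $\pr\be_j$. Since $\pr\wt u_i=u_i+\pr\be_i$, the isometry $\psi=\phi'^{-1}(\phi\oplus\id)$ fixes $x$ and $N$, and acts trivially on $N^\perp/N$. Correcting the images of the classes $\pr\bff_j$ one at a time writes $\psi$ as a product of integral Eichler transformations $E'_{v,a}$. In each of them $v$ has even square and lies in $\pr(\ker z)$, formed now in $X_m$. By Lemma \ref{lem:parity}(2), such a pair $(v,a)$ lifts to an admissible pair. So $\psi$ lifts, and hence so does $\phi\oplus\id$.
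\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The map is well defined by Proposition \ref{prop:stable} and injective by Theorem \ref{thm:main}(2). For surjectivity we destabilise as in \cite{HK88a,LW90,CG}.

Suppose that $L'\oplus\cH^k\cong L(S)\oplus\cH^k$. The image of $\cH^k$ lies in $\ker z$, because $z$ is determined by the marked form. It therefore lifts to a hyperbolic summand of $\pi_2$ of the exterior of $S\subset X_k$. Since $\pi$ is good, the sphere embedding theorem (\cite{FQ}, \cite[Theorem 2.3]{PRT}) realises this summand by $k$ connected summands $S^2\times S^2$ of the exterior. Removing them gives a $\Z_d$-surface in a simply-connected manifold $X'$, with marked form $L'$. We have $\ks(X')=\ks(X)$, and the marking identifies $H_2(X')$ with $H_2(X)$. By Freedman's theorem \cite{FQ}, this identification is induced by a rel.\ boundary homeomorphism.
\end{proof}

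\section{Cancellation}\label{sec:cancel}

This section cancels the hyperbolic summands. Section \ref{sub:local} works one prime at a time, and Section \ref{sub:global} assembles the results. Throughout, $d\geq2$ and $L=L(S)$.

\begin{notation}
Let $\cG(\Q)$, $\cG(\Q_p)$ and $\cG_p$ be the groups of automorphisms of the marked forms $L\otimes\Q$, $L\otimes\Q_p$ and $L\otimes\wh\Z_p$. An element of $\cG(\Q)$ is an isometry of each $\Q(\zeta_m)$-component, for $1\neq m\mid d$, that fixes the radical pointwise. The subgroup $\cG_p\subset\cG(\Q_p)$ is open. Let $\cG(\A)$ be the restricted product over all primes, and let $\wh\cG=\prod_p\cG_p$.

Set $\delta=(\det,\sn)$, where $\det$ is the determinant on each component and $\sn$ is the spinor norm on the $(-1)$-eigenspace. For odd $d$, the second entry is omitted. The kernel of $\delta$ is a product $\bS=\prod_m\bS_m$. Finally, set
\[\cD_p=\{(c/\ol c,\,c(-1))\mid c\in(\Lambda\otimes\wh\Z_p)^\times\}.\]
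\end{notation}

For $m>2$, the group $\bS_m$ is an extension of a special unitary group by a vector group. The group $\bS_2$ is the spinorial kernel of a nondegenerate quadratic form. We use the strong approximation theorem (\cite[Theorem 7.12]{PR}, \cite[104:4]{OM}) in the following form.

\begin{theorem}\label{thm:SA}
Suppose that the form is indefinite on the $\omega$-eigenspace for some $\omega$ of order $m$, and that $n\geq3$ if $m=2$. Then $\bS_m(\Q)$ is dense in $\bS_m(\A)$. In particular $\bS_m(\A)\subset\bS_m(\Q)\wh\cG$.
\end{theorem}

\subsection{Local calculations}\label{sub:local}
Assume condition (ii) of Theorem \ref{thm:unique}. The ring $\Lambda\otimes\wh\Z_p$ is a product of complete local rings. Grouping each with its conjugate decomposes it into rings with involution $\cO$, which we call \emph{blocks}. The group $\cG_p$ decomposes accordingly.

In exactly one block, the \emph{principal} one, $1-t$ is not a unit. This block is local with residue field $\mathbb F_p$, and $B$ vanishes over it. Over any other block, the marking $\pr$ is vacuous and $L\otimes\cO\cong\cO^n$. By (ii), the form then has rank at least two modulo each maximal ideal. Since $\Tr((1-t)^{-1})=1$, there are two orthogonal vectors of unit norm.

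If $\lambda(y,y)$ is a unit and $u\ol u=1$, write $m_{y,u}$ for the isometry that multiplies $y$ by $u$ and fixes $y^\perp$. It lies in $\cG_p$, provided that $u$ has augmentation $1$ when the block is principal.

We need one more family of isometries over the principal block. Suppose that $\cN v=0$ and $\lambda(v,v)=\Tr((1-t)c)$ for a unit $c$. Then $\lambda(y,v)$ is divisible by $1-t$, with quotient well defined modulo $\cN$. So
\begin{equation}\label{eq:tau}
\tau_{v,c}(y)=y-\frac{\lambda(y,v)}{(1-t)c}\,v
\end{equation}
is well defined. It lies in $\cG_p$ and has determinant $t^{-1}\ol c/c$. If $p=2$ and $d$ is even, it acts on the $(-1)$-eigenspace as the reflection in $v$, which has norm $4c(-1)$.

\begin{lemma}\label{lem:delta}
If $p$ is odd, or $d$ is odd, or $S$ is orientable of positive genus, then $\cD_p\subset\delta(\cG_p)$. In the remaining cases $\cD_2\subset\delta(\cG_2)\cdot\{(1,\pm1)\}$.
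\end{lemma}
\begin{proof}
Over a nonprincipal block we have $\delta(m_{y,c/\ol c})=(c/\ol c,1)$. If the block contains the character $t=-1$, then $p$ is odd. A nonsingular binary form over $\mathbb F_p$ represents every nonzero value. So products $m_{y,-1}m_{y',-1}$ realise $(1,u)$ for every $u\in\wh\Z_p^\times$.

Now let $\cO$ be principal, with maximal ideal $\fm$. If $p\nmid d$, then $\cO=\wh\Z_p$ and there is nothing to prove. If $p\mid d$ is odd, then $H_2(X)\neq0$, so some $y$ has unit norm, and we use $m_{y,c/\ol c}$. It remains to treat $p=2$ with $d$ even.

\emph{Orientable surfaces of positive genus.} Take $v_i=\kappa(\gamma_i)$ with $\gamma_1\cdot\gamma_2=1$. By Lemmas \ref{lem:kappa} and \ref{lem:parity}, $\lambda(v_1,v_2)=(1-t)u$ with $u$ a unit, and $\lambda(v_i,v_i)=\Tr((1-t)a_i)$ for some $a_i$. Given a unit $c$, we solve
\[a_1x_1\ol{x_1}+a_2x_2\ol{x_2}+ux_1\ol{x_2}=c\]
by the contraction principle. If $a_2\in\fm$, take $x_1=1$ and solve for $x_2\in\cO$. Otherwise $c-a_2\in\fm$; take $x_2=1$ and solve for $x_1\in\fm$. Thus $\tau_{v,c}$ is defined for $v=x_1v_1+x_2v_2$. Doing the same for the unit $1$ gives $v'$ with $\delta(\tau_{v,c}^{-1}\tau_{v',1})=(c/\ol c,c(-1))$.

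In the other cases it suffices to realise $(1,5)$, and to realise each determinant $c/\ol c$ with some unit spinor norm. Indeed, $-1$ and $5$ generate $\wh\Z_2^\times$ modulo squares.

\emph{Discs.} Here $L\otimes\cO$ is free and unimodular, and it reduces to $H_2(X;\Z_2)$ modulo $\fm$. If $X$ is not spin, there are orthogonal vectors $y_1,y_2$ of unit norm. We use $m_{y_1,c/\ol c}$, together with $m_{y_1,t}^{-1}m_{y_1+(1-t)y_2,t}$, which gives $(1,5)$.

If $X$ is spin, the quadratic form $u\mapsto\frac12u\cdot u$ on $H_2(X;\Z_2)$ is hyperbolic of rank at least four. So the orthogonal complement of $x/d$ contains a hyperbolic pair, which we lift to $y_1,y_2\in\ker z$. By Lemma \ref{lem:parity}(2), $\lambda(y_i,y_i)\in\Tr(\fm)$. Hensel's lemma then gives a hyperbolic pair $\be,\bff$ in the span of $y_1,y_2$. For $c$ of augmentation $1$, the isometry
\[D_c\colon\be\mapsto c\be,\quad\bff\mapsto\ol c^{\,-1}\bff\]
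lies in $\cG_2$, and $\delta(D_c)=(c/\ol c,c(-1))$. This gives all the determinants, and $c=1+s$ gives $(1,5)$.

\emph{Nonorientable surfaces.} Here $d=2$, so $c/\ol c=1$. The lattice $W=\ker\cN\otimes\wh\Z_2$ has rank $n\geq3$, is odd by Lemma \ref{lem:kappa}, and satisfies $2W^*\subset W$. Reflections in its vectors of odd square lie in $\cG_2$. We need two such vectors whose squares differ by $4$ modulo $8$. Write $W=W_0\oplus W_1(2)$ with $W_0,W_1$ unimodular. If $W_0$ has rank at least two, diagonalise it and take $v_1$ and $v_1+2v_2$. Otherwise $W_1$ has rank at least two, so it contains two vectors whose squares differ by $2$ modulo $4$. Add each of these to a generator of $W_0$.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $\be',\bff'$ be a hyperbolic pair in $L\oplus\cH$ with $\pr\be'=\pr\be$ and $\pr\bff'=\pr\bff$. For every $p$ there is an automorphism $\varphi_p$ of the marked form $(L\oplus\cH)\otimes\wh\Z_p$ that takes $(\be,\bff)$ to $(\be',\bff')$ and has $\delta(\varphi_p)\in\cD_p$.
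\end{lemma}
\begin{proof}
Work over a block and write $\be'=c\be+v+c'\bff$. If $c$ is a unit, then $E_{v/c,c'/c}D_c$ takes $\be$ to $\be'$. The preimage of $\bff'$ under this map has the form $E'_{u,a}\bff$, so we can take
\[\varphi_p=E_{v/c,c'/c}\,D_c\,E'_{u,a}.\]
Eichler transformations are unipotent, so $\delta(\varphi_p)=\delta(D_c)$. Over the principal block, the hypothesis shows that $c$ has augmentation $1$ and that each factor preserves $\pr$.

Over another block, we reduce to this case by finding an admissible $(u,a)$ for which
\[\lambda(\be',E'_{u,a}\bff)=c+\lambda(v,u)+c'\ol a\]
is a unit. Any $u$ can be used, with $a=a_0-\lambda(u,u)/(1-t)$ and $\Tr(a_0)=0$.

Suppose that the block is local. As $\be'$ is unimodular, it suffices to show that the vectors $\bff+u+a\be$ span $L\oplus\cH$ over the residue field. If $t^2\neq1$ in this field, the pair $(0,t-t^{-1})$ yields $\be$, and the rest follows. Otherwise the characteristic is odd. The pairs $(\pm u,a)$ then yield $u$, and taking $u$ of unit norm yields $\be$.

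Suppose that the block has two factors. Choose the two components of $u$ so that $c+\lambda(v,u)$ and $c'$ do not both vanish in either residue field. The element $a_0$ is determined by its first component, and each factor excludes at most one residue of it. The residue field contains $t\neq0,1$, so a suitable $a_0$ exists.
\end{proof}

\subsection{Global cancellation}\label{sub:global}

\begin{proposition}\label{prop:cancel}
Assume (ii). If $d$ is even, assume also that $S$ is orientable of positive genus or that the $(-1)$-eigenspace is indefinite. Suppose that $\bS(\A)\subset\cG(\Q)\wh\cG$. Then every marked form that is stably isomorphic to $L$ is isomorphic to $L$.
\end{proposition}
\begin{proof}
For $k\geq1$, the form $L\oplus\cH^k$ satisfies all the hypotheses, by Theorem \ref{thm:SA}. By induction we may therefore assume that $L'\oplus\cH\cong L\oplus\cH$. Then $L'$ is the orthogonal complement of a pair $\be',\bff'$ as in Lemma \ref{lem:trans}, which provides the $\varphi_p$.

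By Witt's theorem, some automorphism $\varphi$ of the marked form $(L\oplus\cH)\otimes\Q$ takes $(\be,\bff)$ to $(\be',\bff')$. We may precompose it with elements of $\cG(\Q)$. Multiplying anisotropic vectors by scalars, we arrange $\det\varphi=1$. The rotations of a rational quadratic space of dimension at least three realise all positive spinor norms, and all spinor norms if the space is indefinite \cite[101:8]{OM}. So we can arrange $\delta(\varphi)=(1,\pm1)$, with either sign available in the indefinite case.

Note that $(1,-1)\in\cD_p$ for all $p$. Lemma \ref{lem:delta} thus allows us to choose the sign, and to precompose each $\varphi_p$ with an element of $\cG_p$, so that $\delta(\varphi_p)=\delta(\varphi)$. The elements $\varphi^{-1}\varphi_p$ fix $\cH$ and define a point of $\bS(\A)$. By hypothesis, $\varphi^{-1}\varphi_p=\gamma k_p$ with $\gamma\in\cG(\Q)$ and $k_p\in\cG_p$. Then $\varphi\gamma=\varphi_pk_p^{-1}$ is rational, and it is an automorphism of the marked form at every prime. It is therefore an automorphism of $L\oplus\cH$, and it carries $L$ to $L'$.
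\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
For $d=1$ we have $L(S')=H_2(X)$, and Theorem \ref{thm:main}(2) applies. For $d\geq2$, condition (i) says that Theorem \ref{thm:SA} applies to every $\bS_m$. Combine Proposition \ref{prop:cancel} with Theorem \ref{thm:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonmin}]
We may assume $d\geq2$. Let $S'$ be the surface of smaller genus, and let $n'=b_2(X)+b_1(S')$, so that $1\leq n'<n$. Both $n$ and $n'$ are congruent to $\sigma_\omega+\eta_K(\omega)$ modulo $2$, so $n'\leq n-2$. The eigenspaces of $L(S')$ give $|\sigma_\omega|+\eta_K(\omega)\leq n'$. By Lemma \ref{lem:seq}, $B$ is a quotient of $L(S')^*$ and hence of $\Lambda^{n'}$. So (i) and (ii) hold.
\end{proof}

\section{Surfaces in $S^4$ and $\C P^2$}\label{sec:appl}

We finish with closed surfaces for which some eigenspace is definite. The following lemma produces new marked forms.

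\begin{lemma}\label{lem:neighbour}
Let $S$ be closed, let $d$ be even, and let $\alpha\in\bS_2(\A)$. Let $\alpha L\subset L\otimes\Q$ be the lattice with completions $\alpha_p(L\otimes\wh\Z_p)$, marked by $\pr$. Then $\alpha L$ is stably isomorphic to $L$.
\end{lemma}
\begin{proof}
Theorem \ref{thm:SA} applies to $L\oplus\cH$ with $m=2$. So $\alpha\oplus\id=\gamma k$, where $\gamma$ is rational and $k$ preserves each completion. Then $\gamma$ is an isomorphism $L\oplus\cH\to\alpha L\oplus\cH$ of marked forms.
\end{proof}

\subsection{The $4$-sphere}

\begin{proof}[Proof of Theorem \ref{thm:S4}]
Since $H_2(S^4)=0$, the surface is nonorientable, the markings are vacuous, and $t$ acts on $L$ by $-1$. The form is odd by Lemma \ref{lem:parity}(3). Its rank is the genus and its signature is $-e/2$. Injectivity thus follows from Theorem \ref{thm:main}(2).

Connected sums of the two standard projective planes realise the diagonal forms. Odd unimodular forms of a given rank and signature constitute one genus, which is a single spinor genus in rank at least three \cite[Section 102]{OM}. In smaller rank they are diagonal. So every such form is isometric to $\alpha L$ with $L$ diagonal, and it is realised by Lemma \ref{lem:neighbour} and Theorem \ref{thm:count}.

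Finally, an odd unimodular form is diagonal if it is indefinite or has rank at most $8$. It is also diagonal if it is the form of a smooth closed simply-connected $4$-manifold \cite{Don}.
\end{proof}

\subsection{The complex projective plane}
We first show that uniqueness fails for definite forms of large rank, in any ambient manifold.

\begin{proposition}\label{prop:nonunique}
Let $S\subset X$ be a closed orientable $\Z_d$-surface of positive genus, with $d$ even and $|\sigma_{-1}|=n\geq11$. Then some homologous $\Z_d$-surface of the same genus is not equivalent to $S$.
\end{proposition}
\begin{proof}
The definite lattice $W=\ker(1+t)\subset L$ has rank $n$, and its isometry type is an invariant of $(X,S)$. By Lemma \ref{lem:delta}, the rotations of $W\otimes\wh\Z_p$ realise all unit spinor norms, for every $p$. So the genus of $W$ is a single spinor genus \cite[Section 102]{OM}. By Watson's theorem \cite{Wat}, a definite lattice of rank at least $11$ is not alone in its genus. Hence $\alpha W\not\cong W$ for some $\alpha\in\bS_2(\A)$. Realise $\alpha L$ by Lemma \ref{lem:neighbour} and Theorem \ref{thm:count}.
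\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CP2}]
Existence is due to Lee and Wilczy\'nski \cite{LW97}. The case $d=1$ is covered by Theorem \ref{thm:unique}, and $(d,g)=(2,0)$ by \cite{CO}. In all other cases $n=2g+1\geq3$, so (ii) holds.

We have $|\sigma_\omega|=2j(d-j)-1$. This equals $n$ only if $g$ is minimal and $j$ is $\lfloor d/2\rfloor$ or $\lceil d/2\rceil$. For odd $d\geq5$, the corresponding roots have order $d$, and $j=1$ gives an indefinite eigenspace of the same order. So (i) holds unless $(d,g)=(3,1)$, or $d$ is even and $g=d^2/4-1$. In the latter case with $d\geq6$, we have $n\geq17$ and Proposition \ref{prop:nonunique} applies. Two cases remain.

\emph{The case $(d,g)=(3,1)$.} The invariant sublattice of the unimodular lattice $L$ is $\langle3\rangle$, generated by the transfer of $[\C P^1]$. Its orthogonal complement $\ker\cN$ is negative definite of rank $6$ and determinant $3$, and it is even by Lemma \ref{lem:parity}. So it is $-E_6$. The automorphisms of $E_6$ of order three without nonzero fixed vectors form one conjugacy class \cite{Car}. The two ways of gluing $\langle3\rangle$ to $-E_6$ differ by $-\id$ on $E_6$. Hence the marked form is unique.

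\emph{The case $(d,g)=(4,3)$.} By Proposition \ref{prop:cancel}, it suffices to show that every $\alpha\in\bS(\A)$ lies in $\cG(\Q)\wh\cG$. Theorem \ref{thm:SA} applies to $\bS_4$, since $|\sigma_{\mathrm i}|=5<7$.

As in Lemma \ref{lem:seq}, the map $L\to H_2(\Sigma_2(S))$ is onto. It therefore takes $\ker\cN$ onto the orthogonal complement $W$ of the invariant sublattice $\langle2\rangle$. The form on $W$ is $\frac12\lambda|_{t=-1}$. It is negative definite of rank $7$ and determinant $2$, and it is even by Lemma \ref{lem:parity}(2). So $W\cong-E_7$, which is alone in its genus. Thus the $(-1)$-component of $\alpha$ is $\gamma^-k^-$, with $\gamma^-\in O(W\otimes\Q)$ and $k_p^-\in O(W\otimes\wh\Z_p)$.

Call a vector \emph{good} if its square is twice a $2$-adic unit. We assert that reflections in good vectors generate $O(W\otimes\wh\Z_2)$. This lattice is $W_3$, where $W_j$ is the sum of $\langle2u\rangle$, for a unit $u$, and $j$ hyperbolic planes. The assertion is clear for $W_0$. Arguing as in Lemma \ref{lem:trans}, $O(W_{j+1})$ is generated by $O(W_j)$, by the isometries of the last hyperbolic plane, and by Eichler transformations along vectors of $W_j$. The isometries of the plane are products of reflections in the good vectors $\be+c\bff$. An Eichler transformation along a good vector is a product of two reflections in good vectors, and good vectors span $W_j$. The assertion follows by induction.

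Lift a good vector to $v\in\ker\cN\otimes\wh\Z_2$. By Lemma \ref{lem:parity}(2), $\lambda(v,v)=\Tr((1-t)c)$ with $c=\ol c$, and $c$ is a unit because the vector is good. So its reflection lifts to the isometry $\tau_{v,c}\in\cG_2$ of \eqref{eq:tau}, which has determinant $t^{-1}$. Hence $k_2^-$ lifts to some $k_2\in\cG_2$ whose determinant on the $\Q(\mathrm i)$-component is a fourth root of unity $\xi$.

For odd $p$, the components of $L\otimes\wh\Z_p$ split off as unimodular summands. So $k_p^-$ also extends to $k_p\in\cG_p$ with determinant $\xi$ on the $\Q(\mathrm i)$-component. Extend $\gamma^-$ to $\gamma\in\cG(\Q)$ with determinant $\xi^{-1}$ on that component. Then
\[\gamma^{-1}\alpha k^{-1}\in\bS_4(\A)\subset\bS_4(\Q)\wh\cG,\]
and so $\alpha\in\cG(\Q)\wh\cG$.
\end{proof}

\end{document}
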